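\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{result}{Result}
\renewcommand{\theresult}{\Alph{result}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cle}{\mathrm{CLE}}
\newcommand{\sle}{\mathrm{SLE}}
\newcommand{\cro}{\mathrm{crs}}
\newcommand{\lop}{\mathrm{loop}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\xc}{x_{\mathrm c}}
\newcommand{\M}{\mathsf M}
\newcommand{\LL}{\mathbf L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\diam}{diam}

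\begin{document}

\title[Random currents: the sharp stability threshold]{Conformal invariance of random currents:\\ interfaces and the sharp stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Xia proved that the critical Ising loops keep their $\cle(3)$ limit, in the sense of annulus crossings, when an independent Bernoulli percolation of intensity at most $3-2\sqrt2$ is added. We determine exactly when this stability holds. The threshold is $\sqrt2-1$. For intensities depending on the mesh $\delta$, we give a necessary and sufficient condition, with a critical window of width $\delta^{13/24+o(1)}$. In the whole stable regime, the cluster boundaries also converge as curves to the nested $\cle(3)$. This applies to the interfaces of the single sourceless critical random current.
\end{abstract}

\maketitle

\section{Introduction}

The graphical representations of the critical planar Ising model have different conformally invariant limits. Spin interfaces converge to $\sle(3)$ and $\cle(3)$ \cite{CDHKS,BH}, FK--Ising interfaces converge to $\sle(16/3)$ \cite{CDHKS}, and the double random current is described by level lines of the Gaussian free field \cite{DLQ}. The conformal invariance of the single random current was asked for in \cite[Question~3]{DC}.

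Three of these models belong to one family. Start from the critical Ising loops and open each edge independently with probability $t$. Write $\xc=\tanh\beta_{\mathrm c}=\sqrt2-1$. The value $t=1-\sqrt{1-\xc^2}$ gives the trace of the sourceless random current \cite{ADTW}, and $t=\xc$ gives the critical FK--Ising model \cite{GJ}. In dual terms, this is bond percolation with parameter $1-t$ on the spin clusters. The physics literature predicts that all $t<\xc$ lie in the universality class of $t=0$ \cite{CK,BKN}.

Chen and Xia \cite[Theorem~7.7]{CX} proved that, for $t\le \xc^2=3-2\sqrt2$, the set of crossed annuli converges to that of the nested $\cle(3)$. To our knowledge, this is the best result so far. The restriction on $t$ comes from a comparison with the double random current, and the theorem makes no statement about interfaces. Here we find the exact range of stability and prove the convergence of interfaces throughout it.

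\subsection{Main results}

Let $D_\delta\subset\delta\Z^2$ approximate a Jordan domain $D$, and let $\eta_\delta$ be the critical Ising loop configuration on $D_\delta$. Let $\omega_\delta$ be the union of $\eta_\delta$ and an independent Bernoulli percolation of intensity $t_\delta\in[0,1]$. Denote by $\pi_4(n)$ the probability of four alternating arms to distance $n$ in the critical FK--Ising model, and set
\begin{equation}\label{e.lambda}
N(n)=n^2\pi_4(n),\qquad \lambda_\delta=(t_\delta-\xc)\,N(1/\delta).
\end{equation}
By \cite{Wu1}, $N(n)=n^{13/24+o(1)}$.

\begin{result}\label{rA}
As $\delta\to0$, in the annulus-crossing topology:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\omega_\delta$ converges to the nested $\cle(3)$ if and only if $\lambda_\delta\to-\infty$;
\item $\omega_\delta$ is asymptotically equal to the critical FK--Ising configuration if and only if $\lambda_\delta\to0$;
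\item $\omega_\delta$ crosses every annulus in the limit if and only if $\lambda_\delta\to+\infty$.
\end{enumerate}
In case {\rm(i)}, the outer boundaries of the clusters of $\omega_\delta$ converge, as a collection of loops, to the same $\cle(3)$ as $\eta_\delta$. So do the inner boundaries.
\end{result}

The precise statement is Theorem~\ref{t.main}. For fixed $t$, stability thus holds exactly when $t<\sqrt2-1$. We do not prove that a limit exists when $\lambda_\delta$ tends to a finite nonzero value.

\begin{result}\label{rB}
The outer and the inner cluster boundaries of the single sourceless critical random current converge jointly to one and the same nested $\cle(3)$. The one-arm exponent of this current is $5/8$.
\end{result}

See Corollaries~\ref{c.rc} and~\ref{c.arm}.

We approach $\omega_\delta$ from above. For $t<\xc$, it is obtained from the FK--Ising configuration by deleting a proportion of the edges outside $\eta_\delta$. An even subgraph contains no bridge, so every bridge may be deleted. We show that the deleted bridges disconnect a free boundary from the bulk. By SLE duality, the boundary is shielded by a finite chain of dual paths that touch in the limit. A resampling argument then shows that, when $\lambda_\delta\to-\infty$, all such contacts are realized by deleted edges.

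Several ideas come from earlier work. The description of spin clusters by chains of touching FK clusters is due to Miller, Sheffield and Werner \cite{MSW} in the continuum, and to K\"ohler-Schindler and Lehmkuehler \cite{KL} on the lattice. FK interfaces are also used to confine Ising loops in \cite{BH}. The exploration in Lemma~\ref{l.near} is that of \cite{CX}. Lemma~\ref{l.stab} adapts an induction of Garban, Pete and Schramm \cite{GPS}. The four-arm scale for independent perturbations of the FK--Ising model is discussed in \cite{DGP}.

\subsection{Outline}

Section~\ref{s.prelim} contains the definitions and the results that we quote. Section~\ref{s.glue} proves the gluing of touching FK clusters. In Section~\ref{s.clusters}, we deduce that each large cluster of $\omega_\delta$ is an Ising loop with small decorations when $\lambda_\delta\to-\infty$. Section~\ref{s.stab} treats small $|\lambda_\delta|$. Results~\ref{rA} and~\ref{rB} are proved in Sections~\ref{s.limits} and~\ref{s.rc}.

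\section{Preliminaries}\label{s.prelim}

\subsection{Definitions}

We write $\Lambda_r(z)=z+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. The open disc of radius $r$ around $z$ is $B(z,r)$, and $\DD=B(0,1)$. Constants $c,C>0$ may change from line to line, and integer parts are omitted. A configuration is identified with its set of open edges. Its \textbf{clusters} are its connected components, including isolated vertices. For graphs $G$ and $H$, we obtain $G-H$ by deleting the vertices of $H$ from $G$.

Fix a bounded open Jordan domain $D$. The graph $D_\delta$ is the part of $\delta\Z^2$ on or inside a simple lattice loop, and these loops converge uniformly to $\partial D$ up to reparametrization.

\subsubsection{Measures and couplings}

Let $G$ be a finite subgraph of $\delta\Z^2$. Under $\P_G$, let $\eta$ be an even subgraph of $G$ chosen with probability proportional to $\xc^{|\eta|}$, and let $(U_e)$ be independent uniform variables on $[0,1]$. Set
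\[
\omega=\eta\cup\{e:U_e\le t\},\qquad \xi=\eta\cup\{e:U_e\le\xc\}.
\]
For $G=D_\delta$ and $t=t_\delta$ we write $\eta_\delta,\omega_\delta,\xi_\delta$. By \cite{GJ}, the law of $\xi$ is the critical FK--Ising measure $\phi^0_G$ with free boundary conditions, whose weights are $\sqrt2^{\,|\xi|}\,2^{\#\text{clusters}}$.

The same joint law is obtained from a set $\M$ of \textbf{marked} edges, which is a Bernoulli percolation of density $s$ independent of $(\eta,\xi)$:
\begin{equation}\label{e.marks}
\begin{aligned}
\omega&=\eta\cup(\xi\setminus\M), & s&=1-t/\xc, &&\text{if } t\le\xc;\\
\omega&=\xi\cup\M, & s&=(t-\xc)/(1-\xc), &&\text{if } t\ge\xc.
\end{aligned}
\end{equation}
In both cases $s_\delta N(1/\delta)\asymp|\lambda_\delta|$. A \textbf{bridge} of $\xi$ is an open edge that lies on no open cycle. Let $\theta(\xi)$ be $\xi$ with its marked bridges removed. Every edge of $\eta$ lies on a cycle of $\eta\subset\xi$, so
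\begin{equation}\label{e.theta}
\omega\subset\theta(\xi)\qquad\text{if }t\le\xc.
\end{equation}
For fixed $\M$, the map $\theta$ is increasing.

\subsubsection{Loops}

Loops are unoriented and compared in the uniform distance up to reparametrization. Let $\mathscr L$ be the space of loop collections with finitely many loops of diameter above any $\eps>0$. Two collections are $\eps$-close if there is a partial matching in which matched loops are $\eps$-close and unmatched loops have diameter at most $2\eps$.

The closed $\delta/4$-neighborhood of a cluster in the sup-norm is bounded by disjoint simple loops: one \textbf{outer boundary} and possibly some \textbf{inner boundaries}. Collecting them over all clusters of $\omega$ defines $\omega^{\mathrm{out}},\omega^{\mathrm{in}}\in\mathscr L$.

\subsubsection{Annulus crossings}

Let $\mathcal A$ be the space of closed topological annuli in $D$. Write $A'<A$ if $A'$ lies in the interior of $A$ and separates its two boundary components. Let $\mathscr H$ be the set of closed $\cS\subset\mathcal A$ such that $A'<A\in\cS$ implies $A'\in\cS$. With the Schramm--Smirnov topology, $\mathscr H$ is compact and metrizable \cite{SS}, \cite[Section~5]{CX}; fix a metric $d_{\mathscr H}$. The convergence $\cS_\delta\to\cS$ means that
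\begin{equation}\label{e.conv}
A\notin\cS\ \Rightarrow\ A\notin\cS_\delta\text{ eventually},\qquad
A'<A\in\cS\ \Rightarrow\ A'\in\cS_\delta\text{ eventually}.
\end{equation}
Let $\omega^\cro$ be the set of annuli whose boundary components are connected by $\omega$. For $L\in\mathscr L$, let $F(L)$ be the set of annuli crossed by a loop of $L$.

\subsection{Known results}

An \textbf{FK measure} is a critical FK--Ising measure with arbitrary boundary conditions, and $\phi$ is the full-plane one. We use freely the domain Markov property, the FKG inequality, comparison of boundary conditions and self-duality \cite{Gri}. In particular, $\phi_G^0$ increases with $G$ and is dominated by $\phi$. The first three facts are stated on $\Z^2$.

\begin{enumerate}[label={\rm(F\arabic*)},leftmargin=*]
\item\label{F.rsw} \emph{Crossings} \cite[Theorem~1.1]{CDH}. A discrete topological rectangle with extremal length bounded above (resp.\ below) is crossed with probability bounded away from $0$ (resp.\ $1$), uniformly in the boundary conditions. We use three standard consequences.
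\begin{itemize}
\item An arm from $\Lambda_m$ to $\partial\Lambda_n$ has probability at most $C(m/n)^c$.
\item The maximal number of disjoint open, or dual-open, crossings of a rectangle or annulus of fixed shape has uniform exponential tails.
\item (Mixing; see also \cite{DHN}.) Given the edges outside $\Lambda_{2n}$, the probability of an event depending on $\Lambda_n$ is within constant factors of its $\phi$-probability.
\end{itemize}

\item\label{F.arms} \emph{Arms.} For a cyclic word $\sigma$, let $\Arm_\sigma(m,n)$ be the event that $\Lambda_n\setminus\Lambda_m$ is crossed by disjoint arms of types $\sigma$, where $1$ means open and $0$ means dual-open. These probabilities are quasi-multiplicative. Requiring the arms to be well separated and to land in prescribed intervals costs a constant factor. Also, $\phi(\Arm_{10110}(m,n))\asymp(m/n)^2$. See \cite[Theorem~1.3, Corollaries~1.4 and~1.5]{CDH} and their proofs. Finally, $\pi_4(m,n):=\phi(\Arm_{1010}(m,n))\ge c(m/n)^{2-c}$ by \cite{DMT}. With $\pi_4(n)=\pi_4(1,n)$, this gives
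\begin{equation}\label{e.N}
(m/n)^2N(n)\le N(m)\le C(m/n)^cN(n),\qquad 1\le m\le n.
\end{equation}

\item\label{F.flower} \emph{Flower domains} \cite[Section~3.1]{DM}. For $n\ge2m$, reveal all FK interfaces starting on $\partial\Lambda_n$ until they return to $\partial\Lambda_n$ or reach $\Lambda_m$. Their endpoints on $\partial\Lambda_m$ are called tips. If there are tips, the unexplored component $\cF$ containing $\Lambda_m$ is called the flower domain. It is bounded by paths between consecutive tips, called petals, which are alternately open and dual-open. The configuration outside influences $\cF$ only through the connections between the open petals. For every $\eps>0$ there is $a>0$ such that, with probability at least $1-\eps$, no two tips are within distance $am$.

\item\label{F.sle} \emph{The Dobrushin interface} \cite{CDHKS,KS}. Let $\gamma_\delta$ be the FK interfaces in uniformly bounded Dobrushin domains. Suppose that conformal maps $g_\delta$ from $(\DD,-1,1)$ onto these marked domains converge locally uniformly to a conformal map. Then $g_\delta^{-1}(\gamma_\delta)$ converges in law, as a curve, to $\sle(16/3)$. In these coordinates no boundary regularity is needed; see also \cite{Kar}.

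\item\label{F.dual} \emph{SLE duality} \cite[Theorem~1.4]{MS}; see also \cite[Theorem~1]{Dub}. Let $\gamma$ be an $\sle(16/3)$ from $p$ to $q$ in a Jordan domain, and fix one of the two closed boundary arcs between $p$ and $q$. Almost surely, $\gamma$ contains a connected set $\beta$ that avoids this arc and has closure $\beta\cup\{p,q\}$. Indeed, the outer boundary of $\gamma$ facing the other arc is an $\sle_\kappa(\kappa-4;\kappa/2-2)$ with $\kappa=3$. The weight $\kappa/2-2$ is on the side of the fixed arc, so this curve meets the arc only at $p$ and $q$. We also use that $\gamma$ visits $p$ and $q$ only at its initial and final times.

\item\label{F.cle} \emph{Ising loops} \cite{BH}, in the form of \cite[Lemma~7.2]{CX}. Each nontrivial cluster of $\eta_\delta$ can be traced by a loop using each of its edges once, so that the resulting collection $\eta_\delta^\lop$ converges in law in $\mathscr L$ to the nested $\cle(3)$ in $D$. We denote the limit by $\LL$. Its loops are simple and disjoint.
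\end{enumerate}

The next bound is standard. We include the argument because we need a non-alternating word.

\begin{lemma}\label{l.six}
For $\sigma\in\{101010,100100\}$, we have $\phi(\Arm_\sigma(m,n))\le C(m/n)^{2+c}$.
\end{lemma}

\begin{proof}
Assume $n\ge2m$, and let $J$ be the number of interfaces crossing the annulus. On $\Arm_\sigma$, one of them lies between the first two arms, and these arms can be replaced by its two sides.

Fix a curve $\gamma$ and condition on its being a crossing interface. Starting from its dual side, reveal successively the closest disjoint arm of each of the next three types. If this succeeds, the event $E=\Arm_{10101}\cup\Arm_{10010}$ occurs. The sixth arm must cross the unexplored region. By \ref{F.rsw}, applied in each dyadic subannulus, this has conditional probability at most $C(m/n)^c$. Summing over $\gamma$ gives $\phi(\Arm_\sigma)\le C(m/n)^c\,\E[J\mathbf 1_E]$.

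By \ref{F.arms} and duality, $\phi(E)\le C(m/n)^2$. Since $J$ has exponential tails, splitting at $J=C\log(n/m)$ gives $\E[J\mathbf 1_E]\le C(m/n)^2\log(n/m)$.
\end{proof}

\section{Gluing of touching clusters}\label{s.glue}

In this section, $\xi$ is sampled from an FK measure and $\M$ is an independent set of marks of density $s$. We work on $\Z^2$ until Corollary~\ref{c.glue}.

\subsection{Pivotal edges}

Consider the annuli
\begin{equation}\label{e.Ak}
A_k=\{z:(5-k)m\le|z|_\infty\le(5+k)m\},\qquad k=1,2,3.
\end{equation}
Call an edge $e$ \textbf{pivotal} if $\xi\cup\{e\}$ crosses $A_3$ while $\xi\setminus\{e\}$ has a dual circuit around the origin in the interior of $A_1$. This circuit must cross $e$, so an open pivotal edge is a bridge.

\begin{lemma}\label{l.piv}
For each $a>0$ there is $c_a>0$ such that the following holds for large $m$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Let $\cF$ be a flower domain around $\Lambda_m$ with exactly four tips, at mutual distances at least $am$. Condition on the two open petals not being connected in $\cF$. With probability at least $c_a$, at least $c_aN(m)$ edges join their clusters.
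\item Under any FK measure on $\Lambda_{16m}$, with probability at least $c$ there are at least $cN(m)$ open pivotal edges. The same holds for closed pivotal edges.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual second moment argument. Let $X$ count the edges with the required property in the box of radius $m/8$, centered at $0$ in (1) and at $(5m,0)$ in (2). In (1), we drop the conditioning and include the disconnection of the petals in the property. This only lowers the probability to be estimated.

Fix an edge $e$ of the box. By \ref{F.arms} and mixing, with probability at least $c\pi_4(m)$ the edge $e$ has the prescribed state and four alternating, well-separated arms run from $e$ to the four sides of the box of radius $m/4$ around it. We extend the arms along four disjoint corridors of width proportional to $m$. In (1), the corridors lead to the four tips. There each arm is attached to its own petal by a crosscut of $\cF$ of the same type, which surrounds the tip at distance between $am/20$ and $am/10$. In (2), the open arms are led across the two boundaries of $A_3$, and the dual arms are joined around the origin in $A_1$. By \ref{F.rsw} and the FKG inequality, applied in one corridor at a time given the other edges, the extension costs a factor depending only on $a$. Hence $\E X\ge c(a)N(m)$.

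If two edges at distance $d$ both contribute to $X$, each has four arms to distance $d/8$, and four arms surround the pair from distance $2d$ to distance $m/2$. By mixing and quasi-multiplicativity, this has probability at most $C\pi_4(d)\pi_4(m)$. Therefore, by \eqref{e.N},
\[
\E X^2\le CN(m)\sum_{2^k\le m}N(2^k)\le CN(m)^2 .
\]
The Paley--Zygmund inequality concludes the proof.
\end{proof}

\subsection{All contacts are glued}

Call a cluster of the restriction of $\xi$ to $\Lambda_{3n}$ \textbf{long} if it meets $\partial\Lambda_{3n}$.

\begin{proposition}\label{p.glue}
For every $\eps>0$ there are $\rho,T>0$ such that, if $sN(n)\ge T$, the following holds with probability at least $1-\eps$ under any FK measure on $\Lambda_{6n}$. Any two distinct long clusters that meet a common box $\Lambda_{\rho n}(z)$, with $z\in\Lambda_n\cap\Z^2$, are joined by a marked edge.
\end{proposition}

The number of near-contacts diverges as $\rho\to0$, and Lemma~\ref{l.piv} gives each only a positive chance of success. We will find many conditionally independent chances for each pair of clusters.

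\begin{proof}
\emph{Step 1: good and bad boxes.}
Perform the exploration of \ref{F.flower} from $\partial\Lambda_{Km}(y)$ to $\Lambda_m(y)$. Call the box $\Lambda_{Km}(y)$ \textbf{bad} if there are at least six tips, or two tips within distance $am$. Call it \textbf{good} if it is not bad and there are four tips.

By Lemma~\ref{l.six}, \ref{F.flower} and mixing, we can choose $a=a(K)$ so that, for large $m$, the box is bad with probability at most $CK^{-2-c}$, whatever the edges outside $\Lambda_{2Km}(y)$. Put $Q=8K$ and $b=c/4$. Fix an integer $K$ so large that this bound is at most $Q^{-2-2b}$ and that $Q^b\ge4$. Fix $\vartheta>0$ with $(2+2b)(1-\vartheta)\ge2+b$. Set $H=(2K+1)^2$ and $\alpha=c_a(1-e^{-c_a})$. All these constants are absolute.

\emph{Step 2: one near-contact forces many.}
Let $\nu$ be a large integer, to be chosen in terms of $\eps$. Choose radii $n=u_0>u_1>\dots>u_\nu$ with $u_{i+1}\le u_i/4$. By Lemma~\ref{l.six} and a covering of $\Lambda_n$ by boxes of radius $u_{i+1}$, the probability that $\Arm_{100100}(u_{i+1},u_i/2)$ occurs around some $z\in\Lambda_n$ for some $i<\nu$ is at most
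\[
C\sum_{i<\nu}(n/u_i)^2(u_{i+1}/u_i)^c .
\]
We fix the ratios $u_i/n$ successively so that this is at most $\eps/3$, and set $\rho=u_\nu/n$.

Suppose that none of these events occurs, and that distinct long clusters $C_1,C_2$ meet $\Lambda_{\rho n}(z)$. In each of the $\nu$ annuli around $z$, both contain a crossing cluster of that annulus. Each of these is bordered by two dual arms. If no face had corners in both $C_1$ and $C_2$, the four dual arms would be disjoint, giving the word $100100$. Hence there are vertices $v_1,\dots,v_\nu$ of $C_1$, one in each annulus, at sup-distance $1$ from $C_2$. Their mutual distances are at least $u_\nu/2$.

\emph{Step 3: every point has many scales that are not bad.}
Let $m_j=Q^j$, and tile the plane by nested grids of squares of side $m_j$. For a vertex $v$, let $y_j(v)$ be the center of its square of side $m_j$, and set $B_j(v)=\Lambda_{Km_j}(y_j(v))$. Let $j_1$ be the largest integer with $Q^{j_1+1}\le u_\nu$. We use the $h$ scales $j_1-h<j\le j_1$.

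The double of $B_j(v)$ lies well inside $\Lambda_{m_{j+1}}(y_{j+1}(v))$. We can therefore apply Step~1 from the largest scale to the smallest. The probability that more than $(1-\vartheta)h$ of the boxes $B_j(v)$ are bad is at most
\[
2^hQ^{-(2+2b)(1-\vartheta)h}\le2^{-h}Q^{-2h}.
\]
As $v$ ranges over $\Lambda_{2n}$, there are at most $C\rho^{-2}Q^{2h}$ distinct sequences of boxes. We can thus fix $h$ so that, with probability at least $1-\eps/3$, every $v\in\Lambda_{2n}$ has at least $\vartheta h$ boxes that are not bad.

By \eqref{e.N}, we can then choose $T$ so that all the $m_j$ in use are large and satisfy $sN(m_j)\ge1$.

\emph{Step 4: conditional independence.}
At each scale, split the boxes contained in $\Lambda_{2n}$ into $H$ families of pairwise disjoint boxes. Put $k=\vartheta\nu/(2H)$. Say that two clusters \emph{share} a good box if each contains one of its open petals. For a family $\mathcal B$, let $E_{\mathcal B}$ be the event that some two distinct long clusters share at least $k$ good boxes of $\mathcal B$ and are not joined by a marked edge. We claim that
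\begin{equation}\label{e.EB}
\P(E_{\mathcal B})\le C(1-\alpha)^k.
\end{equation}

Perform the exploration in every box of $\mathcal B$. Then reveal all edges outside the flower domains of the good boxes. Finally, for each good box, reveal one bit: whether its two open petals are connected in its flower domain. This information determines which petals lie in the same cluster of $\Lambda_{3n}$, and which of these clusters are long.

Given this information, the total number of clusters is a constant plus the sum, over the flower domains, of the number of clusters inside that meet no open petal. The FK weight therefore factorizes. The configurations in the flower domains are independent, each being conditioned only on its own bit.

By Lemma~\ref{l.piv}(1) and $sN(m_j)\ge1$, each box shared by two given distinct clusters contains a marked edge joining them with conditional probability at least $\alpha$. The number of long clusters that meet $\Lambda_{2n}$ has bounded second moment by \ref{F.rsw}. A union bound over pairs proves \eqref{e.EB}.

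\emph{Step 5: averaging over scales.}
Suppose that the likely events of Steps~2 and~3 hold and that $C_1,C_2$ violate the conclusion. Both clusters cross the annulus of each $B_j(v_i)$. So if this box is not bad, it is good and shared by $C_1$ and $C_2$. This gives at least $\vartheta h\nu$ distinct shared boxes, with at most $\nu$ in each of the $hH$ families.

The families containing fewer than $k$ of these boxes account for at most $hHk=\vartheta h\nu/2$ of them. Hence at least $\vartheta h/2$ of the events $E_{\mathcal B}$ occur. By \eqref{e.EB} and Markov's inequality, this has probability at most
\[
2CH\vartheta^{-1}(1-\alpha)^{\vartheta\nu/(2H)}.
\]
This bound depends on neither $\rho$ nor $h$. It is at most $\eps/3$ if $\nu$ was chosen large enough.
\end{proof}

A \textbf{glued path} is a lattice path whose edges are all open, except for at most one, which is marked.

\begin{corollary}\label{c.glue}
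Let $O$ be an open set. Consider FK configurations on subgraphs of $\delta\Z^2$ that, for each compact subset of $O$, eventually contain the whole lattice near it. Assume $s_\delta N(1/\delta)\to\infty$, and let $(Y_\delta)$ be a tight family of random variables defined jointly with the configurations and marks. Every sequence $\delta\to0$ has a subsequence and a coupling under which, almost surely, $Y_\delta$ converges and the following holds.
\begin{itemize}
\item[{\rm(G)}] Suppose that, along a further subsequence, connected subgraphs $S_\delta,S'_\delta$ made of open edges converge in Hausdorff distance to sets of positive diameter with a common point $z\in O$. Then, for each $\eps>0$, they are eventually joined by a glued path in $B(z,\eps)$.
\end{itemize}
\end{corollary}

\begin{proof}
For each box $\Lambda_r(y)$ with rational parameters and $\Lambda_{6r}(y)\subset O$, let $\rho_\delta(y,r)$ be the supremum of the $\rho\le1$ for which the event of Proposition~\ref{p.glue}, transported to that box, holds. By the proposition, every subsequential limit in law of $\rho_\delta(y,r)$ is almost surely positive. Use Skorokhod's theorem to make $Y_\delta$ and these countably many variables converge almost surely along a subsequence.

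For (G), take a small rational box with $z$ in its interior, such that $\Lambda_{3r}(y)$ lies in $B(z,\eps)$ and contains neither limiting set. Then $S_\delta$ and $S'_\delta$ meet long clusters at points tending to $z$. Eventually these clusters are equal or joined by a marked edge.
\end{proof}

\section{Comparison of clusters}\label{s.clusters}

Throughout this section we assume $\lambda_\delta\to-\infty$.

\subsection{Boundary connectivity}

A \textbf{dual domain} is a bounded component $\Omega$ of the complement of a finite connected union of dual edges. It is simply connected. Let $G(\Omega)$ be the graph of primal vertices and edges contained in $\Omega$. Its \textbf{boundary vertices} are those at distance $\delta/2$ from $\partial\Omega$. The next estimate replaces the input from double random currents in \cite{CX}.

\begin{proposition}\label{p.bdy}
Fix $z$ and $0<2R<R'$. Then
\[
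\lim_{\delta\to0}\ \sup_{\Omega,G}\ \P_G\big(\omega\text{ connects }B(z,R)\text{ to a boundary vertex of }G(\Omega)\big)=0,
\]
where $\Omega$ ranges over dual domains with $B(z,2R)\subset\Omega\subset B(z,R')$, and $G$ over subgraphs of $G(\Omega)$.
\end{proposition}

\begin{proof}
Take any sequence of admissible domains $\Omega_\delta$. It suffices to prove convergence along a subsequence. By \eqref{e.theta} and monotonicity, we may replace $\omega$ by $\theta(\xi)$, where $\xi$ has law $\phi^0_{G(\Omega_\delta)}$.

Let $f_\delta:\DD\to\Omega_\delta$ be conformal with $f_\delta(0)=z$. Along a subsequence, $f_\delta$ converges locally uniformly to a conformal map $f$. By the Schwarz lemma, $f_\delta^{-1}(B(z,R))\subset\frac12\DD$. By Wolff's lemma \cite[Section~2.2]{Pom},
\begin{equation}\label{e.wolff}
\sup\{\diam f_\delta^{-1}(E):E\subset\Omega_\delta\text{ connected},\ \diam E\le10\delta\}\longrightarrow0 .
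\end{equation}
Curves that touch $\partial\Omega_\delta$ are lifted to $\overline\DD$ using prime ends.

A path to a boundary vertex can be prolonged by half an edge to $\partial\Omega_\delta$, and its lift then ends on $\partial\DD$. By a finite union bound, it suffices to exclude paths whose lifts end in a fixed short closed arc $I$. Choose an arc with endpoints $p,q$ that contains $I$ in its interior and whose chord avoids $\frac12\overline\DD$. Let $V$ be the region between this arc and its chord.

\emph{Step 1: a Dobrushin interface.}
Follow the dual squares visited by $f_\delta([p,q])$ and erase loops. This gives a simple path $P_\delta$ in $G(\Omega_\delta)$. Join each of its endpoints by a half-diagonal to a dual vertex on $\partial\Omega_\delta$. By \eqref{e.wolff}, the lift of the resulting crosscut converges to the chord $[p,q]$ as a curve.

The crosscut cuts off a Dobrushin domain $\Omega'_\delta$, wired on $P_\delta$ and free along $\partial\Omega_\delta$. The boundary of $f_\delta^{-1}(\Omega'_\delta)$ converges uniformly to $\partial V$. By Rad\'o's theorem \cite[Theorem~2.11]{Pom}, there are conformal maps $h_\delta:\DD\to f_\delta^{-1}(\Omega'_\delta)$, sending $\pm1$ to the marked points, that converge uniformly on $\overline\DD$. Apply \ref{F.sle} with $g_\delta=f_\delta\circ h_\delta$. It shows that the lift of the Dobrushin interface converges in law to an $\sle(16/3)$ curve $\gamma$ in $(V,p,q)$.

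The edges inside $\Omega'_\delta$ meet the rest of $G(\Omega_\delta)$ only on $P_\delta$. We can therefore couple so that, on these edges, $\xi$ is contained in the Dobrushin configuration. Let $\gamma^*_\delta$ be the dual walk running along the dual side of the interface. Its edges are dual-open for $\xi$ or lie on $\partial\Omega_\delta$, so no edge of $\xi$ crosses it. By \eqref{e.wolff}, its lift also converges to $\gamma$.

Apply Corollary~\ref{c.glue} to the dual of $\xi$, with $O=f(\DD)$. We may then assume that, almost surely, (G) holds and the lifts of $\gamma^*_\delta$ converge to $\gamma$ uniformly on $[0,1]$. We parametrize $\gamma$ so that it is constant on no interval.

\emph{Step 2: a finite chain.}
By \ref{F.dual}, $\gamma$ contains a connected set $\beta\subset\DD$ with closure $\beta\cup\{p,q\}$. The compact sets $\gamma^{-1}(\overline\beta)$ and $\gamma^{-1}(I)$ are disjoint. Cover the first by finitely many nondegenerate closed intervals that avoid the second. Keep those whose images meet $\beta$, and call them $J_1,\dots,J_k$.

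The sets $\gamma(J_i)$ are closed and cover $\beta$. So they also cover $p$ and $q$, and the intervals cover the times $0$ and $1$. Declare $i$ and $j$ adjacent if $\gamma(J_i)\cap\gamma(J_j)\cap\beta\neq\emptyset$. Since $\beta$ is connected, this graph is connected.

\emph{Step 3: a barrier.}
For each adjacent pair, choose a common point $w\in\beta$. Choose nondegenerate subintervals of $J_i$ and $J_j$ whose images contain $w$ and lie in $\DD$. By (G), the corresponding pieces of $\gamma_\delta^*$ are eventually joined by a glued dual path in an arbitrarily small neighborhood of $f(w)$.

If this path crosses an edge $e\in\xi$, then $e$ is marked. Moreover, the path and a part of $\gamma^*_\delta$ form a closed dual walk that crosses $\xi$ exactly once, at $e$. Thus $e$ is a bridge, and $e\notin\theta(\xi)$.

Let $\Gamma_\delta$ be the union of the pieces $\gamma^*_\delta(J_i)$ and these glued paths. No edge of $\theta(\xi)$ crosses $\Gamma_\delta$. For small $\delta$, its lift is connected, stays close to $\overline V$, avoids $I$, and meets $\partial\DD$ on both sides of $I$. It therefore separates $I$ from $\frac12\DD$ in $\overline\DD$. Almost surely, the paths to be excluded do not exist for small $\delta$, so their probability tends to $0$.
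\end{proof}

\subsection{Large clusters are decorated loops}

\begin{lemma}\label{l.near}
Fix $0<R<\eps/100$. With probability tending to $1$, every point of every cluster of $\omega_\delta$ of diameter at least $\eps$ is within distance $4R$ of a cluster of $\eta_\delta$ of diameter at least $\eps/5$.
\end{lemma}

\begin{proof}
Cover a neighborhood of $\overline D$ by finitely many discs $B(z,R)$, and fix one of them. Let $Z$ consist of the lattice points of $\Lambda_\eps(z)\setminus\Lambda_{\eps/4}(z)$, together with the vertices of $\Lambda_{\eps/4}(z)$ that $\eta_\delta$ connects to the outside of this box. If $Z$ meets $B(z,3R)$, the conclusion holds for all points of $B(z,R)$.

Otherwise, remove from the plane the boundaries of the dual squares centered at points of $Z$, and let $\Omega$ be the component of $z$. Since $Z$ is connected, $\Omega$ is a dual domain, and $B(z,2R)\subset\Omega\subset B(z,\eps)$. No edge of $\eta_\delta$ leaves $\Omega$, and the value of $Z$ puts no constraint on the edges inside $\Omega$. Given $Z$, the configuration on $G=D_\delta\cap G(\Omega)$ therefore has law $\P_G$.

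A cluster of $\omega_\delta$ of diameter at least $\eps$ that meets $B(z,R)$ must leave $\Omega$. It thus contains a path in $G$ from $B(z,R)$ to a boundary vertex. By Proposition~\ref{p.bdy}, the conditional probability of this tends to $0$ uniformly in $Z$.
\end{proof}

Let $\Delta_\delta$ be the smallest number such that every cluster $\cC$ of $\omega_\delta$ contains a cluster $C$ of $\eta_\delta$, called its \textbf{core}, for which all components of $\cC-C$ have diameter at most $\Delta_\delta$.

\begin{theorem}\label{t.core}
If $\lambda_\delta\to-\infty$, then $\Delta_\delta\to0$ in probability.
\end{theorem}

\begin{proof}
Fix $\eps>0$, and let $\mathcal N_\delta$ be the set of clusters of $\eta_\delta$ of diameter at least $\eps/5$. They are disjoint connected subsets of $\xi_\delta$, which is dominated by $\phi$. By \ref{F.rsw}, $\E|\mathcal N_\delta|$ is bounded as $\delta\to0$.

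For a set $S$, let $q_\delta(S,R)$ be the $\phi$-probability, on $\delta\Z^2$, that an open path of diameter at least $\eps$ stays within distance $R$ of $S$. For every simple loop $\ell$,
\begin{equation}\label{e.tube}
\lim_{R\to0}\limsup_{\delta\to0}q_\delta(\ell,R)=0.
\end{equation}
Indeed, cut $\ell$ at points $z_1,\dots,z_k$ into arcs of diameter less than $\eps/2$. Given $r>0$, for small $R$ such a path must meet one of the discs $B(z_i,r)$. This has probability at most $Ck(r/\eps)^c$, and $r$ is arbitrary.

Let $E_{\delta,R}$ be the event that, for some $C\in\mathcal N_\delta$, the graph $\omega_\delta-C$ contains a path of diameter at least $\eps$ within distance $R$ of $C$. Given that a fixed graph $C$ is a cluster of $\eta_\delta$, the configuration on $D_\delta-C$ has law $\P_{D_\delta-C}$. Hence $\omega_\delta-C$ is dominated by $\phi$. Summing over $C$ gives, for every $\alpha>0$,
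\[
\P(E_{\delta,R})\le\alpha\,\E|\mathcal N_\delta|+\P\Big(\max_{C\in\mathcal N_\delta}q_\delta(C,R)>\alpha\Big).
\]
Realize the convergence in \ref{F.cle} almost surely. The elements of $\mathcal N_\delta$ then approach finitely many disjoint simple loops. By \eqref{e.tube}, the last probability vanishes as $\delta\to0$ and then $R\to0$. Hence so does $\P(E_{\delta,R})$. So does the probability that two elements of $\mathcal N_\delta$ are within distance $2R$.

Outside these events and the exceptional event of Lemma~\ref{l.near}, applied with $R/4$, a cluster $\cC$ of diameter at least $\eps$ lies within distance $R$ of a single $C\in\mathcal N_\delta$. Since $E_{\delta,R}$ fails, all components of $\cC-C$ have diameter less than $\eps$. In particular $\cC$ meets $C$, and so contains it. Smaller clusters can be given any core. Thus $\Delta_\delta\le\eps$.
\end{proof}

\section{Comparison of crossings near the threshold}\label{s.stab}

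A \textbf{modification} of $\xi$ is any configuration that agrees with $\xi$ outside $\M$. By \eqref{e.marks}, $\omega$ is one. We read $\Arm_{1010}$ as the event that the annulus contains two distinct crossing clusters. Let $W(i,j)$ be the event that some modification belongs to $\Arm_{1010}(2^i,2^j)$. Under $\phi$, set $w(i,j)=\P(W(i,j))$ and $p(i,j)=\pi_4(2^i,2^j)$, both equal to $1$ if $j\le i$.

\begin{lemma}\label{l.stab}
There are $c_0,C_0>0$ such that $w(i,j)\le C_0\,p(i,j)$ whenever $0\le i\le j$, $2^j\le n$ and $sN(n)\le c_0$.
\end{lemma}

\begin{proof}
The claim is clear for $j-i\le2$. Otherwise, suppose that a modification realizes $W(i,j)$, but $\xi\notin\Arm_{1010}(2^{i+1},2^{j-1})$. Restore the edges of the smaller annulus to their states in $\xi$, one at a time. At some step, changing a marked edge $e$ destroys the event $\Arm_{1010}(2^i,2^j)$. At that step, with $e$ closed, its endpoints lie in distinct clusters that both reach the boundary of the larger annulus.

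Let $v$ be an endpoint of $e$, with $2^k\le|v|_\infty<2^{k+1}$ and $i<k<j$. Then $W(i,k-2)$, $W(k+3,j)$ and the translate of $W(0,k-3)$ to $v$ all occur. None of them depends on $e$. By mixing,
\[
w(i,j)\le p(i+1,j-1)+Cs\sum_{i<k<j}4^k\,w(i,k-2)\,w(0,k-3)\,w(k+3,j).
\]
We use induction on $j$ and, for fixed $j$, downward induction on $i$. Quasi-multiplicativity and \eqref{e.N} bound the right-hand side by $C_1\,p(i,j)\big(1+C_0^3\,sN(n)\big)$, with $C_1$ absolute. Take $C_0\ge2C_1$ and $c_0=C_0^{-3}$.
\end{proof}

\begin{corollary}\label{c.stab}
Let $A'<A$ be annuli in $D$, and let $d$ be the distance from $A'$ to $\partial A$. If $\delta$ is small and $sN(d/\delta)\le c_0$, then the probability that some modification of $\xi_\delta$ crosses $A$ while another does not cross $A'$ is at most
\[
C(\diam A/d)^2\,sN(d/\delta).
\]
\end{corollary}

\begin{proof}
Change the first modification into the second on the edges meeting $A'$, one edge at a time. At some step, closing a marked edge destroys the crossing of $A$. Some modification then has four arms from that edge to distance $d/4$. There are at most $C(\diam A/\delta)^2$ possible edges. Now apply mixing and Lemma~\ref{l.stab}.
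\end{proof}

\section{Identification of limits}\label{s.limits}

\subsection{Convergence of boundaries}

\begin{lemma}\label{l.top}
Let $X_\delta$ be compact connected sets, each bounded by finitely many disjoint simple polygons. Suppose that loops $\ell_\delta\subset X_\delta$ converge to a simple loop $\ell$. Suppose also that every point of $X_\delta$ is joined to $\ell_\delta$ by a path in $X_\delta$ of diameter $o(1)$, uniformly. Then the outer boundary and one inner boundary of $X_\delta$ converge to $\ell$ as loops. The largest diameter of the other inner boundaries tends to $0$.
\end{lemma}

\begin{proof}
Nearby points of $\ell$ are joined by a short arc of $\ell$. The hypotheses therefore imply that the sets $X_\delta$ are uniformly locally connected and converge to $\ell$ in Hausdorff distance.

Consider the two complementary components of $X_\delta$ containing $\infty$ and a fixed point inside $\ell$. They converge to the two sides of $\ell$ in the Carath\'eodory sense. By uniform local connectedness, their normalized Riemann maps converge uniformly on $\overline\DD$ \cite[Corollary~2.4]{Pom}, after an inversion for the unbounded one. The boundary values give the two convergent loops.

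Any other component $H_\delta$ lies within distance $o(1)$ of $\ell$. Suppose that its diameter stays bounded below along a subsequence. After a homeomorphism of the plane, we may assume that $\ell$ is the unit circle. Since $H_\delta$ is simply connected, the argument has a continuous branch on it. Hence there are points $p,q\in H_\delta$ and a radial segment $S$ of length $o(1)$, at distance bounded below from $p$ and $q$, such that $X_\delta\cup S$ separates $p$ from $q$.

By uniform local connectedness, $S\cap X_\delta$ is contained in a continuum $X'\subset X_\delta$ of diameter $o(1)$. Neither $X_\delta$ nor $S\cup X'$ separates $p$ from $q$, and their intersection $X'$ is connected. By Janiszewski's theorem \cite[Section~1.1]{Pom}, their union does not separate $p$ from $q$. This is a contradiction.
\end{proof}

\subsection{Proof of Result~\ref{rA}}

\begin{theorem}\label{t.main}
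Let $t_\delta\in[0,1]$, and define $\lambda_\delta$ by \eqref{e.lambda}.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $\lambda_\delta\to-\infty$, then
\[
(\eta_\delta^\lop,\omega_\delta^{\mathrm{out}},\omega_\delta^{\mathrm{in}},\omega_\delta^\cro)\longrightarrow(\LL,\LL,\LL,F(\LL))
\]
in law in $\mathscr L^3\times\mathscr H$. The same holds for any random configuration between $\eta_\delta$ and $\omega_\delta$, and so for edge-dependent intensities bounded by $t_\delta$. Conversely, if $\omega_\delta^\cro\to F(\LL)$ in law, then $\lambda_\delta\to-\infty$.
\item $d_{\mathscr H}(\omega_\delta^\cro,\xi_\delta^\cro)\to0$ in probability if and only if $\lambda_\delta\to0$.
\item $\omega_\delta^\cro\to\mathcal A$ in probability if and only if $\lambda_\delta\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Sufficiency in {\rm(i)}.}
By \ref{F.cle} and Theorem~\ref{t.core}, we may assume that $\eta_\delta^\lop\to\LL$ and $\Delta_\delta\to0$ almost surely. Every cluster of $\eta_\delta$ of diameter above $\Delta_\delta$ is the core of its cluster in $\omega_\delta$. Every cluster of $\omega_\delta$ lies within distance $\Delta_\delta+\delta$ of its core. So distinct loops of $\LL$ correspond to distinct clusters of $\omega_\delta$, and these account for all clusters of diameter bounded below.

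Lemma~\ref{l.top}, applied to the $\delta/4$-neighborhoods of these clusters, gives the convergence of $\omega_\delta^{\mathrm{out}}$ and $\omega_\delta^{\mathrm{in}}$. The Hausdorff convergence of the clusters gives both conditions in \eqref{e.conv} with $\cS=F(\LL)$. Finally, replacing $\omega_\delta$ by a configuration between $\eta_\delta$ and $\omega_\delta$ cannot increase $\Delta_\delta$.

\emph{Sufficiency in {\rm(ii)}.}
Let $(\cS,\cS')$ be a subsequential limit of $(\omega_\delta^\cro,\xi_\delta^\cro)$. Consider annuli $A''<A'<A$ bounded by polygons with rational vertices. By Corollary~\ref{c.stab}, \eqref{e.N} and \eqref{e.conv}, almost surely $A\in\cS$ implies $A''\in\cS'$, and $A\in\cS'$ implies $A''\in\cS$. Every annulus is a limit of such polygonal annuli smaller than it. Since $\cS$ and $\cS'$ are closed, they are equal.

\emph{Sufficiency in {\rm(iii)}.}
It is enough to show that each $A\in\mathcal A$ is crossed with probability tending to $1$. Choose a closed rectangle in $D$ whose left side lies in the hole of $A$ and whose right side lies in the unbounded component of the complement of $A$. Let $k_\delta$ be the maximal number of disjoint dual top-to-bottom crossings for $\xi_\delta$. It is tight by \ref{F.rsw}. By Menger's theorem and duality, there is a left-to-right path with at most $4k_\delta$ closed edges.

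Apply Corollary~\ref{c.glue} with $Y_\delta=k_\delta$. Every subsequence has a further one along which the boundedly many open pieces of this path converge. Discard the limits that are points. The remaining limits form a chain from the left side to the right side in which consecutive sets intersect. By (G), the corresponding pieces are eventually connected in $\xi_\delta\cup\M=\omega_\delta$. Thus, almost surely, $\omega_\delta$ crosses $A$ for all small $\delta$.

\emph{Necessity.}
Center the annuli \eqref{e.Ak} at a point of $D$, with $m\delta=r$ small and fixed. By Lemma~\ref{l.piv}(2), there is $c_1>0$, independent of $r$, such that for small $\delta$
\begin{equation}\label{e.pos}
\P(A_3\in\xi_\delta^\cro,\ A_1\notin\eta_\delta^\cro)\ge c_1,\qquad
\P(A_1\notin\xi_\delta^\cro)\ge c_1.
\end{equation}
For the first bound, recall that an open pivotal edge is a bridge and so is not in $\eta_\delta$. If $\lambda_\delta$ is bounded, \eqref{e.N} lets us choose $r$ so that Corollary~\ref{c.stab} applies to $A_1<A_2$ and to $A_2<A_3$, with a bound at most $c_1/2$.

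For (i), suppose that $\lambda_\delta$ is bounded below along a subsequence. Apply the preceding remark to $\min(t_\delta,\xc)$ and use \eqref{e.pos}. This gives
\[
\P(A_2\in\omega_\delta^\cro,\ A_1\notin\eta_\delta^\cro)\ge c_1/2 .
\]
Any joint limit $(F(\LL),\cS)$ of $(\eta_\delta^\cro,\omega_\delta^\cro)$ satisfies $F(\LL)\subset\cS$. By \eqref{e.conv}, it also satisfies $A_2\in\cS\setminus F(\LL)$ with positive probability. So $\cS$ and $F(\LL)$ have different laws.

For (iii), suppose that $\lambda_\delta$ is bounded above along a subsequence. Using $\max(t_\delta,\xc)$ in the same way gives $\P(A_2\notin\omega_\delta^\cro)\ge c_1/2$. Hence $\omega_\delta^\cro$ does not converge to $\mathcal A$.

For (ii), suppose that $|\lambda_\delta|$ is bounded away from $0$ along a subsequence. By Lemma~\ref{l.piv}(2) and \eqref{e.N}, with probability bounded below there is a marked pivotal edge, open if $t_\delta<\xc$ and closed if $t_\delta>\xc$. Then one of $\omega_\delta,\xi_\delta$ crosses $A_3$ and the other does not cross $A_1$. By \eqref{e.conv}, the two coordinates of any joint limit differ with positive probability.
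\end{proof}

\section{Application to the random current}\label{s.rc}

\subsection{Interfaces}

The sourceless critical random current $\mathbf n_\delta$ assigns nonnegative integers to the edges of $D_\delta$, with even sum at each vertex. Its weight is $\prod_e\beta_{\mathrm c}^{\mathbf n_e}/\mathbf n_e!$. The odd edges have the law of $\eta_\delta$. Given these, every other edge is nonzero independently with probability $1-1/\cosh\beta_{\mathrm c}<\xc$. So Theorem~\ref{t.main}(i) applies to the trace $\hat{\mathbf n}_\delta=\{e:\mathbf n_e>0\}$.

\begin{corollary}\label{c.rc}
The triple $(\eta_\delta^\lop,\hat{\mathbf n}_\delta^{\mathrm{out}},\hat{\mathbf n}_\delta^{\mathrm{in}})$ converges in law in $\mathscr L^3$ to $(\LL,\LL,\LL)$.
\end{corollary}

\subsection{The one-arm exponent}

On $\Z^2$, let $\eta$ be the set of domain walls of the full-plane critical Ising model on the dual lattice, and define $\omega$ as before.

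\begin{corollary}\label{c.arm}
For every fixed $t<\xc$, and in particular for the random current,
\[
\P(\omega\text{ connects }0\text{ to }\partial\Lambda_n)=n^{-5/8+o(1)}.
\]
\end{corollary}

\begin{proof}
We use two facts on the spin model. Two nearest-neighbor arms of opposite signs cross $\Lambda_n\setminus\Lambda_m$ with probability $(m/n)^{5/8+o(1)}$ as $n/m\to\infty$ \cite{Wu2}, \cite[Theorem~1.1]{KL}. The spins also satisfy the mixing property stated in \ref{F.rsw} \cite[Corollary~5.4]{Wu2}. Two such arms force a path of $\eta$ between them, which gives the lower bound by translation invariance.

For the upper bound, fix a large $K$ and work under $\P_{\Lambda_{2Km}}$, which corresponds to $+$ boundary conditions. Let $m\to\infty$. By Theorem~\ref{t.core} and Lemma~\ref{l.top}, outside an event of vanishing probability, a cluster of $\omega$ crossing $\Lambda_{Km}\setminus\Lambda_m$ has a core whose two large boundaries both cross $\Lambda_{Km/2}\setminus\Lambda_{2m}$. The spin is constant along each of these boundaries. The two signs differ, because the loop tracing the core has winding number $\pm1$ around the inner one.

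By mixing, for large $m$ and given the spins outside $\Lambda_{2Km}$, the annulus $\Lambda_{Km}\setminus\Lambda_m$ is therefore crossed by $\omega$ with probability at most $K^{-5/8+o(1)}$, where $o(1)\to0$ as $K\to\infty$. Multiply these bounds over $m=(4K)^j$, and let $n\to\infty$ and then $K\to\infty$.
\end{proof}

\end{document}
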